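\documentclass[final,1p,times]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\mb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\qv}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\begin{frontmatter}
\title{Global well-posedness of 3D hydrodynamic-type equations with a conservative L\'evy noise -- abstract framework and applications}
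\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We prove that a linear noise which conserves energy and is driven by three scalar processes makes the Navier--Stokes equations in $\R^3$ globally well posed, with probability one and for all data of finite energy. The noise is a fluctuating odd viscosity. Its driver may be a Brownian motion of arbitrarily small intensity or an $\alpha$-stable process with $\alpha>3/2$. Solutions are unique in the whole energy class, satisfy the energy equality and do not blow up. The proof rests on an abstract theorem that allows general multiplicative L\'evy forcing and also covers the magneto-hydrodynamic (MHD) and Boussinesq equations. For a rougher driver we obtain global well-posedness of the 3D Euler equations in $L^2$, with uniqueness among all weak solutions of bounded energy.
\end{abstract}
\end{frontmatter}

\section{Introduction.}

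Let $\VV\subset\HH$ be Hilbert spaces. In the applications they consist of fields on $\R^3$ and carry the norms of $H^1$ and $L^2$. We study the equation
\begin{align}
du+[\cA u+\cB(u,u)]\,dt&=f\,dt+\sum_{j=1}^m\cD_ju\diamond dw^j+G(t,u)\,dW\nonumber\\
&\quad+\int_{Y_0}F(t,u(t^-);y)\,\tilde\eta(dt,dy)+\int_{Y\setminus Y_0}F(t,u(t^-);y)\,\eta(dt,dy).\label{E:main}
\end{align}
Here $W$ is a cylindrical Wiener process and $\eta$ is a Poisson random measure. The operators $\cD_j$ are skew-adjoint and commute, $w$ is an $\R^m$-valued process, and $\diamond$ denotes Stratonovich (Marcus) integration.

For $w=0$, Motyl \cite{Mo} constructed martingale solutions of \eqref{E:main} in unbounded 3D domains. This construction leaves open whether the solution is unique, whether it is a function of the noise, and whether it stays regular. Without noise, uniqueness and regularity are now known to fail. Leray solutions of the Navier--Stokes equations are not unique, with a force \cite{ABC} or without one \cite{HWY}, and a smooth force can produce blow-up \cite{OAI,LR}. It is natural to ask whether a noise that removes no energy can restore well-posedness.

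We show that it can. The model case is
\begin{equation}\label{E:NSintro}
du+[(u\cdot\nabla)u-\nu\Delta u]\,dt+\nabla dp=f\,dt+dw\times\Delta u,\qquad \diver u=0\quad\text{in }\R^3,
\end{equation}
with the last term understood in the sense of $\diamond$. For a fixed vector $z$, the term $z\times\Delta u$ is the odd (Hall) viscosity of a chiral fluid \cite{Av,dW}. It is local and Galilean invariant, and its flow preserves every $H^k$ norm. If $w$ is a Brownian motion of any positive intensity, we prove that almost every path of $w$ has the following property. For \emph{every} divergence-free $u_0\in L^2$ and \emph{every} $f\in L^2_tH^{-1}_x$, equation \eqref{E:NSintro} has exactly one solution in $L^\infty_tL^2_x\cap L^2_tH^1_x$. This solution satisfies the energy equality, and it is smooth in space for all time if the data are smooth.

The abstract result, Theorem \ref{T:main}, adds one main hypothesis to the usual ones. After conjugation by the flow of the $\cD_j$, the integral of $\cB$ over a time interval $I$ must map $\HH\times\HH$ into $\VV'$ with norm $O(|I|^\gamma)$ for some $\gamma>1/2$. We show that every solution in the energy class then has almost half a derivative in time with values in $\HH$. With this regularity the nonlinear term becomes a small perturbation on short intervals. No compactness argument is needed.

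\bigskip\noindent
We obtain global well-posedness for
\begin{itemize}
\item the Navier--Stokes, MHD and Boussinesq equations with odd viscosity driven by a Brownian motion, or by a L\'evy process of index $\alpha>3/2$;
\item the MHD equations with no odd viscosity, in a spatially uniform magnetic field $\dot w$, where $w$ is a fractional Brownian motion of Hurst index $\mathsf H<1/3$;
\item the Euler equations with odd viscosity driven by a fractional Brownian motion with $\mathsf H<2/5$. Here all weak solutions of bounded energy conserve energy, and the inviscid limit holds strongly in $L^2$.
\end{itemize}
The viscous results allow the forcing terms $G$ and $F$, and $G$ may depend on $\nabla u$.

\bigskip\noindent
Earlier results on regularization of the 3D Navier--Stokes equations by noise are mostly of two kinds. A strong transport noise with many modes prevents blow-up with high probability, for regular data in a given ball; see Flandoli and Luo \cite{FL} and Agresti \cite{Ag}. A superlinear It\^o noise, which does not conserve energy, prevents blow-up almost surely for regular data \cite{BZZ,BFZ}; see also \cite{Ch}. On the other hand, forced non-uniqueness persists under additive and linear multiplicative noise \cite{BJLZ,HZZ}. For Wiener and Poisson forcing there are conditional uniqueness theorems \cite{CGy}. We know of no published result in which a conservative noise gives almost sure well-posedness for all data of finite energy.

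For the deterministic equations, a strong linear dispersion gives global regularity for data that are small compared with its strength. This is known for fast rotation \cite{BMN} and for a constant magnetic field \cite{BSS}. Weak solutions of the Euler equations are not unique \cite{DS}. With transport noise, probabilistically strong solutions of these equations have been constructed in a dissipative, measure-valued sense \cite{GL}.

The mechanism we use comes from dispersive equations. White noise dispersion was studied by de Bouard and Debussche \cite{dBD} and by Debussche and Tsutsumi \cite{DT}. Irregular paths were introduced by Catellier and Gubinelli \cite{CaG}. Chouk and Gubinelli \cite{ChG} combined them with Young integration to solve modulated Schr\"odinger equations; see \cite{CGLLO} for the Korteweg--de Vries equation. These papers are the closest to ours. What we add is the parabolic theory in the energy class with L\'evy forcing, uniqueness with no assumption of regularity in time, and the analysis of the resonances of the fluid equations.

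Our applications are in the whole space; we do not treat boundaries. We make no claim about additive noise or ordinary transport noise acting alone. The Euler result does not cover Brownian $w$.

\bigskip\noindent
Section \ref{S:statement} states the hypotheses and the abstract theorem. Sections \ref{S:aux} and \ref{S:stab} contain the estimates, and Section \ref{S:exist} completes the proof. Section \ref{S:appl} gives the applications. The appendices treat irregular paths and the Euler equations.

\section{Statement of the problem}\label{S:statement}

Let $\HH$ be a real separable Hilbert space with norm $|\cdot|$, and let $\Lambda\ge1$ be a self-adjoint operator in $\HH$. Put $\VV=D(\Lambda)$ and $\|x\|=|\Lambda x|$, so that $\VV\subset\HH\subset\VV'$. For $N\ge1$ let $P_N=1_{[1,N]}(\Lambda)$, and let $P_\infty$ be the identity. Fix $T>0$.

\bigskip\noindent
\textbf{Assumptions.}
\begin{description}
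\item[(A.1)] $\cA:\VV\to\VV'$ is linear and bounded.
\item[(B.1)] $\cB:\VV\times\VV\to\VV'$ is bilinear and bounded. The form $b(x_1,x_2,x_3)=\langle\cB(x_1,x_2),x_3\rangle$ changes sign when $x_2$ and $x_3$ are exchanged.
\item[(B.2)] For some $\kappa\in(1,2)$, all $x_1,x_2\in\VV$ and all $x_3\in D(\Lambda^\kappa)$,
\[
|b(x_1,x_2,x_3)|+|b(x_2,x_1,x_3)|\le C|x_1|\,\|x_2\|\,|\Lambda^\kappa x_3|.
\]
\item[(C.1)] $u_0\in\HH$ and $f\in L^2(0,T;\VV')$. The filtered space $(\Omega,\mathcal F,\mathbb F,\PP)$ satisfies the usual conditions. It carries a cylindrical $\mathbb F$-Wiener process $W$ and an independent time-homogeneous $\mathbb F$-Poisson random measure $\eta$ on $Y$. The intensity $\mu$ of $\eta$ is $\sigma$-finite and $\mu(Y\setminus Y_0)<\infty$.
\item[(F.1)] $F:[0,T]\times\HH\times Y\to\HH$ is measurable. The maps $F(t,\cdot\,;\cdot):\HH\to L^2(\mu;\HH)$ are Lipschitz and bounded at $0$, uniformly in $t$.
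\item[(G.1)] $G$ is measurable. The maps $G(t,\cdot)$ from $\VV$ into the Hilbert--Schmidt operators with values in $\HH$ are Lipschitz and bounded at $0$, uniformly in $t$. For some $c>0$, with $x=x_1-x_2$,
\[
2\langle\cA x,x\rangle-\|G(t,x_1)-G(t,x_2)\|_{HS}^2\ge c\|x\|^2-C|x|^2.
\]
\item[(D.1)] $U(z)=\exp\sum_jz^j\cD_j$, $z\in\R^m$, is a strongly continuous group of orthogonal operators on $\HH$ that commute with $\Lambda$. The process $w$ is adapted and c\`adl\`ag, with $w(0)=0$.
\end{description}
Write $U_r=U(w(r^-))$ and
\[
b_r(x_1,x_2,x_3)=b(U_rx_1,U_rx_2,U_rx_3)=\langle B_r(x_1,x_2),x_3\rangle.
\]
These forms satisfy (B.1) and (B.2) with the same constants. The essential hypothesis is the following.
\begin{description}
\item[(D.2)] There are $\gamma\in(\frac12,1)$ and an a.s.\ finite random variable $K$ such that
\begin{equation}\label{E:D}
\Bigl|\int_s^tb_r(x_1,x_2,x_3)\,dr\Bigr|\le K(t-s)^\gamma|x_1|\,|x_2|\,\|x_3\|
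\end{equation}
for all $0\le s<t\le T$ and all $x_1,x_2,x_3\in\VV$.
\end{description}
We denote by $K_t$ the best constant in \eqref{E:D} for subintervals of $[0,t]$.

As usual, the term with $dw$ is removed by a change of variables. Put
\begin{gather*}
\hat A(r,x)=U_r^{-1}\Bigl[f(r)-\cA U_rx+\int_{Y\setminus Y_0}F(r,U_rx;y)\,\mu(dy)\Bigr],\\
\hat G(r,x)=U_r^{-1}G(r,U_rx),\qquad\hat F(r,x;y)=U_r^{-1}F(r,U_rx;y),\\
M_v(t)=\int_0^t\hat G(r,v(r))\,dW(r)+\int_0^t\!\!\int_Y\hat F(r,v(r^-);y)\,\tilde\eta(dr,dy).
\end{gather*}
The map $\hat A(r,\cdot):\VV\to\VV'$ is Lipschitz. By (F.1) and (G.1) there is $\delta>0$ such that, with $x=x_1-x_2$,
\begin{equation}\label{E:mono}
2\langle\hat A(r,x_1)-\hat A(r,x_2),x\rangle+(1+\delta)\|\hat G(r,x_1)-\hat G(r,x_2)\|_{HS}^2\le-\delta\|x\|^2+C|x|^2.
\end{equation}
For $n\in\mathbb N\cup\{\infty\}$ consider the equation
\begin{equation}\tag{$E_n$}
v(t)=u_0+\int_0^t\bigl[\hat A(r,v)-P_nB_r(P_nv,P_nv)\bigr]\,dr+M_v(t),\qquad t\in[0,T].
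\end{equation}

\begin{definition}\label{D:sol}
A \textbf{solution} of $(E_n)$ is an adapted process $v$, c\`adl\`ag in $\VV'$, such that almost surely $\sup_t|v(t)|+\int_0^T\|v\|^2dt<\infty$ and $(E_n)$ holds in $\VV'$. A process $u$ is a \textbf{solution} of \eqref{E:main} if $v(t)=U(-w(t))u(t)$ solves $(E_\infty)$.
\end{definition}

Neither an energy inequality nor a moment bound is part of the definition.

\begin{remark}
In all our applications the $\cD_j$ are bounded on $P_N\HH$. Suppose that $w$ is an $\mathbb F$-L\'evy process independent of $(W,\eta)$. Then $w$ and $M_v$ have zero covariation. It\^o's product formula, applied to $U(w)P_Nv$ and to $U(-w)P_Nu$, shows that Definition \ref{D:sol} is equivalent to the Marcus equation \eqref{E:main} tested against $\bigcup_NP_N\HH$. For a standard Brownian motion the noise term is $\sum_j(\cD_ju\,dw^j+\frac12\cD_j^2u\,dt)$.
\end{remark}

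We write $\qv M$ for the scalar quadratic variation of an $\HH$-valued martingale $M$.

\begin{theorem}\label{T:main}
Under the above assumptions the following hold.
\begin{itemize}
\item[(i)] Equation \eqref{E:main} has a solution $u$ on the given probability space, and any two solutions are indistinguishable. The solution is adapted to the augmented filtration generated by $(w,W,\eta)$.
\item[(ii)] Its paths are c\`adl\`ag in $\HH$. With $v=U(-w)u$,
\begin{gather}
\E\Bigl[\sup_{t\le T}|v(t)|^2+\int_0^T\|v\|^2dt\Bigr]\le C\bigl(1+|u_0|^2+\|f\|^2_{L^2(0,T;\VV')}\bigr),\label{E:bound}\\
|v(t)|^2=|u_0|^2+2\int_0^t\langle\hat A(r,v),v\rangle\,dr+2\int_0^t(v(r^-),dM_v)+\qv{M_v}_t.\label{E:energy}
\end{gather}
\item[(iii)] The map $(u_0,f)\mapsto u$ from $\HH\times L^2(0,T;\VV')$ to $L^\infty(0,T;\HH)\cap L^2(0,T;\VV)$ is continuous in probability.
\end{itemize}
\end{theorem}

If $F=0$ and $G=0$, the theorem applies to each fixed path $w$ satisfying \eqref{E:D}. The exceptional null set is then the same for all $u_0$ and $f$.

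\section{Auxiliary results from functional analysis -- a trilinear estimate}\label{S:aux}

Fix $\sigma\in(1-\gamma,\frac12)$ and put $\eps=\gamma+\sigma-1$. Then $0<\eps<\gamma-\frac12$. For a function $x$ on $I=[s,t)\subset[0,T]$ define
\begin{gather*}
\cE_I(x)=\sup_I|x|+\|x\|_{L^2(I;\VV)},\qquad
[x]_I=\sup_{0<h<|I|}h^{-\sigma}\Bigl(\int_s^{t-h}|x(r+h)-x(r)|^2dr\Bigr)^{1/2},\\
\cN_I(x)=\cE_I(x)+[x]_I.
\end{gather*}
We omit the subscript when $I=[0,T)$. These quantities increase with $I$, and they do not increase under $P_N$ or $1-P_N$. Moreover, $[P_Nx]_I\uparrow[x]_I$ as $N\to\infty$. Constants may depend on $T$ and on the constants in the assumptions, but not on $K$ or $I$.

\begin{lemma}\label{L:tri}
Let $\cN_I(x_i)<\infty$ for $i=1,2,3$, and let $x_3$ be bounded in $\VV$. Put $\Xi=\sum_i\cN_I(x_i)\prod_{k\ne i}\cE_I(x_k)$. Then
\[
\Bigl|\int_Ib_r(x_1(r),x_2(r),x_3(r))\,dr\Bigr|\le CK_t\,|I|^\eps\,\Xi.
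\]
If $P_Nx_i=0$ for some $i$, then $|I|^\eps$ can be replaced by $N^{-2\eps}$.
\end{lemma}

\begin{proof}
Divide $I$ into $2^j$ intervals of length $h_j=2^{-j}|I|$. Let $y_1,y_2,y_3$ be $\VV$-valued functions that are constant on each of them. By \eqref{E:D},
\[
\Bigl|\int_Ib_r(y_1,y_2,y_3)\,dr\Bigr|\le K_th_j^{\gamma-1}\int_I|y_1|\,|y_2|\,\|y_3\|\,dr.
\]
By antisymmetry the same bound holds with $y_2$ and $y_3$ exchanged on the right. H\"older's inequality therefore gives, for \emph{each} $i\in\{1,2,3\}$,
\begin{equation}\label{E:step}
\Bigl|\int_Ib_r(y_1,y_2,y_3)\,dr\Bigr|\le K_th_j^{\gamma-1}\|y_i\|_{L^2(I;\HH)}\prod_{k\ne i}\cE_I(y_k).
\end{equation}

Let $x^j$ be the step function obtained by averaging $x$ over the intervals of level $j$. Averaging increases neither $\cE_I$ nor the norm of $L^2(I;\HH)$. By Jensen's inequality,
\[
\|x^{j+1}-x^j\|^2_{L^2(I;\HH)}\le\|x-x^j\|^2_{L^2(I;\HH)}\le\frac2{h_j}\int_0^{h_j}h^{2\sigma}[x]_I^2\,dh\le2h_j^{2\sigma}[x]_I^2.
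\]
Let $S$ be the integral to be estimated, and let $S_j=\int_Ib_r(x_1^j,x_2^j,x_3^j)\,dr$. We have $x_i^j\to x_i$ in $L^2(I;\VV)$, and $x_3^j\to x_3$ in $\VV$ boundedly a.e. Hence $S_j\to S$.

Write $S_{j+1}-S_j$ as a sum of three terms, the $i$-th of which has $x_i^{j+1}-x_i^j$ in the $i$-th place. Applying \eqref{E:step} with that $i$ gives $|S_{j+1}-S_j|\le CK_th_j^\eps\Xi$. Thus
\[
|S|\le|S_j|+CK_th_j^\eps\,\Xi\qquad\text{for every }j\ge0.
\]
By \eqref{E:step}, $|S_0|\le K_t|I|^{\gamma-1/2}\Xi$. This proves the first claim.

For the second claim we may assume $|I|>N^{-2}$. Choose $j$ with $\frac12N^{-2}<h_j\le N^{-2}$. Since $\|x_i\|_{L^2(I;\HH)}\le N^{-1}\cE_I(x_i)$, \eqref{E:step} gives $|S_j|\le CK_tN^{1-2\gamma}\Xi\le CK_tN^{-2\eps}\Xi$.
\end{proof}

\begin{lemma}\label{L:incr}
Let $\cE_I(v)<\infty$, and suppose that for $q<r$ in $I$
\[
v(r)-v(q)=\int_q^r(\alpha+\beta)\,dr'+M(r)-M(q),
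\]
where $\alpha\in L^2(I;\VV')$, $\beta\in L^1(I;\VV')$ and $M\in L^2(I;\HH)$. Let $N<\infty$ and $x=P_Nv$. There are functions $\varphi_h:I\to P_N\HH$, $0<h<|I|$, with $\cE_I(\varphi_h)\le2\cE_I(x)$ and $[\varphi_h]_I\le2[x]_I$, such that
\[
[x]_I^2\le[M]_I^2+C\|\alpha\|_{L^2(I;\VV')}\,\cE_I(v)+C\sup_h\Bigl|\int_I\langle\beta,\varphi_h\rangle\,dr\Bigr|.
\]
\end{lemma}

\begin{proof}
Let $D(q)=x(q+h)-x(q)$ for $q\in[s,t-h)$, and let $D=0$ elsewhere. Put $\varphi_h(r)=h^{-1}\int_{r-h}^rD(q)\,dq$. The bound on $\cE_I(\varphi_h)$ is clear. By Young's convolution inequality,
\[
\|\varphi_h(\cdot+l)-\varphi_h\|_{L^2(\R;\HH)}\le2\min(1,l/h)\|D\|_{L^2(\R;\HH)}\le2\,l^\sigma[x]_I.
\]
Pair the equation on $(q,q+h)$ with $D(q)$ and integrate in $q$. Fubini's theorem gives
\[
\|D\|^2_{L^2(\R;\HH)}\le h\int_I\langle\alpha+\beta,\varphi_h\rangle\,dr+h^\sigma[M]_I\|D\|_{L^2(\R;\HH)}.
\]
Absorb the last factor, divide by $h^{2\sigma}$, and use $2\sigma<1$.
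\end{proof}

\begin{lemma}\label{L:mart}
If $M$ is a square integrable $\HH$-valued martingale with $M(0)=0$, then $\E[M]^2\le C\,\E\qv M_T$.
\end{lemma}

\begin{proof}
Let $\omega(h)=\|M(\cdot+h)-M\|_{L^2(0,T-h;\HH)}$. Orthogonality of increments gives $\E\,\omega(h)^2\le h\,\E\qv M_T$. Since $\omega(h)\le\omega(l)+\omega(h-l)$, we have $\omega(h)\le\frac2h\int_0^h\omega(l)\,dl$. Hence $[M]^2\le4\int_0^Tl^{-1-2\sigma}\omega(l)^2dl$, and it remains to take expectations.
\end{proof}

\section{Regularity in time and stability results}\label{S:stab}

\subsection{Regularity in time}

Lemma \ref{L:tri} needs $[v]<\infty$, which Definition \ref{D:sol} does not assume. We now show that it holds automatically.

\begin{lemma}\label{L:time}
Let $v$ solve $(E_n)$, where $n\in\mathbb N\cup\{\infty\}$. Then almost surely
\[
[v]\le C(1+K_T)\bigl(1+\cE(v)+\|f\|_{L^2(0,T;\VV')}+[M_v]\bigr)^3<\infty,
\]
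with $C$ independent of $n$.
\end{lemma}

\begin{proof}
Lemma \ref{L:mart} and localization give $[M_v]<\infty$ a.s. Fix a path, and put $a_N=[P_Nv]$ and $\cE=\cE(v)$. We apply Lemma \ref{L:incr} with $\alpha=\hat A(r,v)$ and $\beta=-P_nB_r(P_nv,P_nv)$. Since $\beta\in L^1(0,T;\VV')$ and $\|\varphi_h\|\le2N\cE$, we first get the crude bound
\begin{equation}\label{E:crude}
a_N^2\le C_0N
\end{equation}
with a finite $C_0\ge1$ that depends on the path.

To improve it, put $x=P_nv$, $x'=P_{N^\kappa}x$ and $\varphi=P_n\varphi_h$. Then $|x-x'|\le N^{-\kappa}\|v\|$ and $|\Lambda^\kappa\varphi|\le2N^\kappa\cE$. By (B.2),
\[
\int_0^T|b_r(x,x,\varphi)-b_r(x',x',\varphi)|\,dr
=\int_0^T|b_r(x-x',x,\varphi)+b_r(x',x-x',\varphi)|\,dr\le C\cE^3.
\]
We have $[x']\le a_{N^\kappa}$ and $[\varphi]\le2a_N\le2a_{N^\kappa}$, and these are finite by \eqref{E:crude}. Lemma \ref{L:tri} gives
\[
\Bigl|\int_0^Tb_r(x',x',\varphi)\,dr\Bigr|\le CK_T\,\cE^2(\cE+a_{N^\kappa}).
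\]
Let $S\ge1$ be the right-hand side in the statement, with $C$ large. Put $\bar a_N=\max(1,a_N)$. We have shown that $\bar a_N^2\le S\,\bar a_{N^\kappa}$ for all $N\ge1$. Iterating $j$ times and using \eqref{E:crude},
\[
\bar a_N\le S\,\bigl(\bar a_{N^{\kappa^j}}\bigr)^{2^{-j}}\le S\,\bigl(C_0N^{\kappa^j}\bigr)^{2^{-j-1}}.
\]
Since $\kappa<2$, the right-hand side tends to $S$ as $j\to\infty$. Hence $[v]=\sup_Na_N\le S$.
\end{proof}

\subsection{Stability}

Let $n_1,n_2\ge n$, where infinite values are allowed. Let $v_1$ solve $(E_{n_1})$. Let $v_2$ solve $(E_{n_2})$ with possibly another initial value and with the additional terms
\[
\int_0^te\,dr+\int_0^tg\,dW+\int_0^t\!\!\int_Yk\,d\tilde\eta
\]
on the right, where $e,g,k$ are predictable. Put $d=v_1-v_2$ and
\[
\Delta^2=|d(0)|^2+\E\int_0^T\Bigl(\|e\|_{\VV'}^2+\|g\|_{HS}^2+\int_Y|k|^2d\mu\Bigr)dr.
\]
The process $\Theta(t)=K_t+\cN_{[0,t)}(v_1)+\cN_{[0,t)}(v_2)$, with $\Theta(0)=0$, is adapted, non-decreasing and left-continuous. Therefore
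\[
\tau_R=\inf\{t:\Theta(t)>R\}\wedge T
\]
is a stopping time, and $\Theta(\tau_R)\le R$.

\begin{lemma}\label{L:stab}
For every $R\ge1$ there is $C_R$, independent of $n$, $n_1$ and $n_2$, such that
\[
\E\Bigl[\sup_{t\le\tau_R}|d(t)|^2+\int_0^{\tau_R}\|d\|^2dt\Bigr]\le C_R\bigl(\Delta^2+n^{-4\eps}\bigr).
\]
\end{lemma}

\begin{proof}
Assume $\Delta<\infty$ and write $\tau=\tau_R$. Let $\ell\le1$, let $s$ be a multiple of $\ell$, and put $I=[s\wedge\tau,(s+\ell)\wedge\tau)$. Let $Z=\cN_I(d)$, so that $Z\le R$. The constants below do not depend on $\ell$.

On $\bar I$ the process $d$ has the form considered in Lemma \ref{L:incr}. Here $\alpha=\hat A(r,v_1)-\hat A(r,v_2)-e$, and $\beta$ is the difference of the nonlinear terms. We take for $M$ the martingale part of $d$, started at $s\wedge\tau$ and stopped at $(s+\ell)\wedge\tau$. The Lipschitz conditions give
\begin{equation}\label{E:aM}
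\E\int_I\|\alpha\|_{\VV'}^2dr+\E\qv M_T\le C\,\E\int_I\|d\|^2dr+C\Delta^2.
\end{equation}

\medskip\noindent\textbf{Step 1.} Let $\varphi:I\to P_N\HH$, with $N<\infty$ and $\cN_I(\varphi)\le2Z$. The difference between $b_r(P_{n_i}v_i,P_{n_i}v_i,P_{n_i}\varphi)$ and $b_r(v_i,v_i,\varphi)$ is a sum of three terms. Each has one argument in the range of $1-P_{n_i}$. Moreover,
\[
b_r(v_1,v_1,\varphi)-b_r(v_2,v_2,\varphi)=b_r(d,v_1,\varphi)+b_r(v_2,d,\varphi).
\]
The two parts of Lemma \ref{L:tri} now give, for every interval $J\subset I$,
\begin{equation}\label{E:beta}
\Bigl|\int_J\langle\beta,\varphi\rangle\,dr\Bigr|\le C_R\Psi,\qquad\Psi:=\ell^\eps Z^2+n^{-2\eps}Z.
\end{equation}

\medskip\noindent\textbf{Step 2.} The process $P_Nd$ is an $\HH$-valued semimartingale. Apply It\^o's formula to $|P_Nd|^2$, use \eqref{E:beta} with $\varphi=P_Nd$, and let $N\to\infty$. For $t\in\bar I$ we obtain
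\begin{equation}\label{E:ito}
|d(t)|^2\le|d(s\wedge\tau)|^2+2\int_{s\wedge\tau}^t\langle\alpha,d\rangle\,dr+2\int_{s\wedge\tau}^t(d(r^-),dM)+\qv M_t+C_R\Psi.
\end{equation}
Put $X=\E|d(s\wedge\tau)|^2+\Delta^2+\E\Psi$. Take expectations in \eqref{E:ito} at the right end of $I$. We use \eqref{E:mono}, (F.1), Young's inequality for the terms with $e,g,k$, and $\int_I|d|^2dr\le\ell Z^2\le\Psi$. This gives
\[
\E\int_I\|d\|^2dr\le C_RX.
\]
By Davis's inequality, the expected supremum of the martingale term in \eqref{E:ito} is at most $\frac12\E\sup_I|d|^2+C\,\E\qv M_T$. With \eqref{E:aM} this yields
\[
\E\sup_{\bar I}|d|^2\le C_RX.
\]

\medskip\noindent\textbf{Step 3.} Apply Lemma \ref{L:incr}, use \eqref{E:beta} with $\varphi=\varphi_h$, and let $N\to\infty$. By Lemma \ref{L:mart}, \eqref{E:aM} and Step 2 we get $\E[d]_I^2\le C_RX$. Altogether,
\[
\E Z^2+\E\sup_{\bar I}|d|^2\le C_R\bigl(\E|d(s\wedge\tau)|^2+\Delta^2+\ell^\eps\,\E Z^2+n^{-2\eps}\,\E Z\bigr).
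\]
Choose $\ell$ with $C_R\ell^\eps\le\frac14$, and apply Young's inequality to the last term. Since $Z\le R$, the terms with $\E Z^2$ can be absorbed. Induction over the finitely many values of $s$ completes the proof.
\end{proof}

\section{Existence and uniqueness of solutions}\label{S:exist}

\subsection{Galerkin approximation}

\begin{lemma}\label{L:gal}
For $n<\infty$, equation $(E_n)$ has a solution $v_n$ with c\`adl\`ag paths in $\HH$. It satisfies \eqref{E:energy}, and it satisfies \eqref{E:bound} with a constant independent of $n$.
\end{lemma}

\begin{proof}
We use the variational existence theorem for monotone equations with jumps \cite{Gy,BLZ}, in the following special case. Let the coefficients be predictable and square integrable at $0$. Let them be uniformly Lipschitz as maps $\VV\to\VV'$, $\VV\to HS$ and $\HH\to L^2(\mu;\HH)$, and let \eqref{E:mono} hold. Then there is a unique solution. It is c\`adl\`ag in $\HH$, belongs to $L^2(\Omega;L^\infty(0,T;\HH)\cap L^2(0,T;\VV))$, and obeys It\^o's formula for the square of the norm.

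Let $\pi_j$ be the radial retraction onto the ball of radius $j$ in $\HH$. The map $x\mapsto P_nB_r(P_n\pi_jx,P_n\pi_jx)$ is globally Lipschitz in $\HH$, and its value is orthogonal to $x$. The theorem therefore applies to the equation with this nonlinearity, and the solution satisfies \eqref{E:energy}. From \eqref{E:mono} with $x_2=0$, Gronwall's lemma and Davis's inequality we get \eqref{E:bound}, uniformly in $j$ and $n$. The solutions for different $j$ agree until they leave the smaller ball. Letting $j\to\infty$ gives $v_n$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

\noindent\textbf{Step 1. Uniqueness.} Let $v_1,v_2$ solve $(E_\infty)$. By Lemma \ref{L:time}, $\Theta(T)<\infty$ a.s., so $\tau_R=T$ for large $R$. Lemma \ref{L:stab} with $\Delta=0$ and $n=\infty$ gives $v_1=v_2$.

\medskip\noindent\textbf{Step 2. Existence.} By Lemmas \ref{L:gal} and \ref{L:mart}, $\cE(v_n)$ and $[M_{v_n}]$ are bounded in $L^2(\Omega)$. By Lemma \ref{L:time}, $\cN(v_n)$ is bounded in probability. Thus, for the pair $v_{n_1},v_{n_2}$, we have $\PP(\tau_R<T)\to0$ as $R\to\infty$, uniformly in $n_1,n_2$.

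Lemma \ref{L:stab} now shows that $(v_n)$ is Cauchy in probability, uniformly in time in $\HH$ and in $L^2(0,T;\VV)$. Its limit $v$ is adapted and c\`adl\`ag in $\HH$. The Lipschitz terms of $(E_n)$ converge. For $x\in\VV$, (B.1) gives
\[
b_r(P_nv_n,P_nv_n,P_nx)\to b_r(v,v,x)\quad\text{in }L^1(0,T),\text{ in probability}.
\]
Hence $v$ solves $(E_\infty)$. Identity \eqref{E:energy} passes to the limit, and \eqref{E:bound} follows from Fatou's lemma.

The construction can be carried out in the augmented filtration of $(w,W,\eta)$. It then yields a solution for $\mathbb F$ as well, which equals $v$ by Step 1. This proves (i) and (ii).

\medskip\noindent\textbf{Step 3. Continuity.} Let $(u_0^j,f^j)\to(u_0,f)$, with solutions $v^j$. As in Step 2, $\cN(v^j)$ is bounded in probability. Lemma \ref{L:stab} with $n=\infty$, $e=U_r^{-1}(f^j-f)$ and $g=k=0$ gives (iii). \qed

\section{Applications}\label{S:appl}

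In this section the domain is $\R^3$ and $\Lambda=(1-\Delta)^{1/2}$. We write $L^2_\sigma$ for the divergence-free fields in $L^2$, $\Pi$ for the projection onto $L^2_\sigma$, and $T_h$ for translation by $h\in\R^3$. Each nonlinearity is a sum of forms
\[
b_0(x_1,x_2,x_3)=\int(x_1\cdot\nabla x_2)\cdot x_3=-\int(x_1\cdot\nabla x_3)\cdot x_2,\qquad\diver x_1=0.
\]
The embeddings $H^1\subset L^4\cap L^6$ and $H^{1/2}\subset L^3$ give the bounds in (B.1) and (B.2), with $\kappa=3/2$. The operators $\cA$ below have constant coefficients and satisfy (G.1) with $G=0$. Only (D.2) needs work.

Following \cite{CaG}, put $\Gamma_{s,t}(\zeta)=\int_s^te^{i\zeta\cdot w(r)}dr$. We call $w$ \emph{$\rho$-irregular} if there are $\gamma\in(\frac12,1)$ and an a.s.\ finite $K$ such that
\begin{equation}\label{E:irr}
|\Gamma_{s,t}(\zeta)|\le K(t-s)^\gamma(1+|\zeta|)^{-\rho},\qquad\zeta\in\R^3,\quad0\le s<t\le T.
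\end{equation}

\begin{lemma}\label{L:irr}
Each of the following processes in $\R^3$ is $\rho$-irregular for every $\rho\in(0,\alpha/2)$:
\begin{itemize}
\item[(a)] a L\'evy process with $\E e^{i\zeta\cdot w(t)}=e^{-t\psi(\zeta)}$ and $\operatorname{Re}\psi(\zeta)\ge c|\zeta|^\alpha$ for large $|\zeta|$;
\item[(b)] a non-zero multiple of a fractional Brownian motion with Hurst index $\mathsf H=1/\alpha\in(0,1)$.
\end{itemize}
\end{lemma}

For fractional Brownian and stable processes this is known \cite{CaG,GG}. A proof is given in Appendix A. Brownian motion corresponds to $\alpha=2$.

The next lemma applies to all the viscous systems of this section.

\begin{lemma}[No blow-up]\label{L:reg}
Let the assumptions of Theorem \ref{T:main} hold for one of the systems below.
\begin{itemize}
\item[(a)] Let $u_0\in\VV$ and $f\in L^2(0,T;\HH)$. Suppose that for $x\in\VV$ and $h\in\R^3$
\[
\|T_hG(t,x)-G(t,T_hx)\|_{HS}^2+\int_Y|T_hF(t,x;y)-F(t,T_hx;y)|^2\mu(dy)\le C|h|^2(1+\|x\|^2).
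\]
Then $u\in L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$ almost surely.
\item[(b)] Let $F=0$, $G=0$, $u_0\in H^k$ and $f\in L^2(0,T;H^{k-1})$, where $k\ge1$. Then $u\in L^\infty(0,T;H^k)\cap L^2(0,T;H^{k+1})$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Translations commute with $\Lambda$, $\cA$ and $U$, and they preserve $b$. Thus $v_2=T_hv$ solves $(E_\infty)$ with additional terms as in Lemma \ref{L:stab}. By the hypotheses and \eqref{E:bound}, $\Delta^2\le C|h|^2$. The stopping time $\tau_R$ for the pair $v,T_hv$ does not depend on $h$. Divide the estimate of Lemma \ref{L:stab} by $|h|^2$ and let $h\to0$. By Fatou's lemma,
\[
\E\Bigl[\sup_{t\le\tau_R}|\nabla v|^2+\int_0^{\tau_R}\|\nabla v\|^2dt\Bigr]<\infty.
\]
Since $\tau_R=T$ for large $R$ and $U$ preserves Sobolev norms, (a) follows.

(b) The case $k=1$ is (a). Let $k\ge2$, and suppose the claim holds for $k-1$. Put $d=T_hv-v$. Multiplication is bounded from $H^k\times H^{k-1}$ to $H^{k-1}$, so
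\[
\|B_r(T_hv,T_hv)-B_r(v,v)\|_{H^{k-2}}\le C\|v\|_{H^k}\|d\|_{H^{k-1}}.
\]
The right-hand side is square integrable in time. The energy identity in $H^{k-1}$ gives
\[
\frac{d}{dt}\|d\|_{H^{k-1}}^2+c\|d\|_{H^k}^2\le C(1+\|v\|_{H^k}^2)\|d\|_{H^{k-1}}^2+C|h|^2\|f\|_{H^{k-1}}^2.
\]
Apply Gronwall's lemma, divide by $|h|^2$, and let $h\to0$.
\end{proof}

The condition in (a) holds, for instance, for additive L\'evy forcing with finite second moment in $H^1$.

\subsection{Stochastic Navier--Stokes equations}

\noindent\textbf{Function spaces and operators.} Let $\HH=L^2_\sigma$, $\cA=-\nu\Delta$ with $\nu>0$, $b=b_0$ and $\cD_j=\partial_j\curl$ for $j=1,2,3$. For divergence-free $u$,
\[
(z\cdot\nabla)\curl u=z\times\Delta u+\nabla(z\cdot\curl u).
\]
Hence \eqref{E:main} is equation \eqref{E:NSintro} with the additional forcing terms $G$ and $F$.

On the plane $\xi^\perp$ the symbol $i\xi\times{}$ of $\curl$ has the eigenvalues $\pm|\xi|$. Let $\Pi_\pm(\xi)$ be its orthogonal eigenprojections; this is the helical decomposition \cite{Wa}. Then $U(z)$ is the Fourier multiplier
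\[
\sum_\pm e^{\pm i|\xi|\xi\cdot z}\,\Pi_\pm(\xi),
\]
and (D.1) holds. Three waves with frequencies $\xi_1+\xi_2+\xi_3=0$ and helical signs $s_j=\pm1$ interact with the phase $e^{i\Phi\cdot w}$, where
\[
\Phi=a_1\xi_1+a_2\xi_2+a_3\xi_3\in\R^3,\qquad a_j=s_j|\xi_j|.
\]

\medskip\noindent\textbf{Resonances.} Let $N$ and $M$ be the largest and the smallest of the $|\xi_j|$. Put $D=\max_{i,j}|a_i-a_j|$, so that $N-M\le D\le2N$.

\begin{lemma}\label{L:phase}
We have $|\Phi|\ge MD/3$.
\end{lemma}

\begin{proof}
For distinct $i,j,k$ we have $2\xi_i\cdot\xi_j=a_k^2-a_i^2-a_j^2$. Expanding both sides gives the identity
\[
2|\Phi|^2=\sum_{i<j}\Sigma_{ij}^2,\qquad\Sigma_{ij}=(a_i-a_j)(a_i+a_j-a_k).
\]
By symmetry, let $a_1=N$, $|a_2|=q$ and $|a_3|=M$. Then $M\le q\le N\le q+M$. There are four cases:
\[
\begin{array}{ll}
(a_2,a_3)=(q,M):&|\Sigma_{13}|=(N-M)(N+M-q)\ge(N-M)M,\\
(a_2,a_3)=(q,-M):&|\Sigma_{23}|=(q+M)(N-q+M)\ge NM,\\
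(a_2,a_3)=(-q,M):&|\Sigma_{23}|=(q+M)(N+q-M)\ge N^2,\\
(a_2,a_3)=(-q,-M):&|\Sigma_{13}|=(N+M)(N-M+q)\ge N^2.
\end{array}
\]
In the first case $D=N-M$, and in the others $D\le2N$. Thus $\sqrt2\,|\Phi|\ge MD/2$.
\end{proof}

For non-negative $\mathfrak m,F_1,F_2,F_3$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{E:CS}
\int_{\xi_1+\xi_2+\xi_3=0}\mathfrak m\prod_jF_j(\xi_j)\le\sup_{\xi_1}\|\mathfrak m\|_{L^2(d\xi_3)}\prod_j\|F_j\|_{L^2}.
\end{equation}

\begin{lemma}\label{L:mult}
If $\mathfrak m=|\Phi|^{-3/4}$ or $\mathfrak m=D|\Phi|^{-5/4}$, the left-hand side of \eqref{E:CS} is at most $C\prod_j\|F_j\|_{L^2}$.
\end{lemma}

\begin{proof}
By symmetry we may restrict to the region $N=|\xi_1|\ge q=|\xi_2|\ge M=|\xi_3|$. Fix $\xi_1$. After integration over the angle around $\xi_1$,
\[
d\xi_3=2\pi\frac{Mq}N\,dM\,dq\le2\pi M\,dM\,dq.
\]
The variable $q$ ranges over an interval of length $\min(M,N-M)\le2M(N-M)/N$. By Lemma \ref{L:phase} and $D\ge N-M$, in the two cases
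\[
\mathfrak m^2\le CM^{-3/2}(N-M)^{-3/2}\qquad\text{and}\qquad\mathfrak m^2\le CM^{-5/2}(N-M)^{-1/2}.
\]
Hence
\[
\int\mathfrak m^2\,d\xi_3\le\frac CN\int_0^N\Bigl(\frac M{N-M}\Bigr)^{\pm1/2}dM=\frac{C\pi}2,
\]
and \eqref{E:CS} applies.
\end{proof}

\noindent\textbf{Solution of the Navier--Stokes equations.}

\begin{cor}\label{C:NS}
Let $w$ be an adapted c\`adl\`ag $\frac34$-irregular process, for instance a non-zero multiple of a Brownian motion, or a process from Lemma \ref{L:irr} with $\alpha>3/2$. Assume (C.1), (F.1) and (G.1). Then Theorem \ref{T:main} and Lemma \ref{L:reg} hold for the Navier--Stokes equations with the noise $dw\times\Delta u$.
\end{cor}

\begin{proof}
Write $b_0$ with the derivative on its third argument, and decompose the arguments into helical components. By Plancherel's theorem,
\[
\Bigl|\int_s^tb_r(x_1,x_2,x_3)\,dr\Bigr|\le C\sum_{s_1,s_2,s_3}\int_{\xi_1+\xi_2+\xi_3=0}|\Gamma_{s,t}(\Phi)|\,|\hat x_1(\xi_1)|\,|\hat x_2(\xi_2)|\,|\xi_3|\,|\hat x_3(\xi_3)|.
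\]
Now \eqref{E:irr} and Lemma \ref{L:mult} give \eqref{E:D}.
\end{proof}

\subsection{Magneto-hydrodynamic equations (MHD)}

\noindent\textbf{Function spaces and operators.} The unknown is the pair $(u,\mb)$ of velocity and magnetic field, in $\HH=L^2_\sigma\times L^2_\sigma$. We scale $\mb$ so that the coupling constant is one. For $\nu,\nu_1>0$ let $\cA(u,\mb)=(-\nu\Delta u,-\nu_1\Delta\mb)$. For $x_i=(u_i,\mb_i)$ let
\[
b(x_1,x_2,x_3)=b_0(u_1,u_2,u_3)+b_0(u_1,\mb_2,\mb_3)-b_0(\mb_1,u_2,\mb_3)-b_0(\mb_1,\mb_2,u_3).
\]
This form is antisymmetric in $x_2,x_3$. We consider two noises:
\begin{align*}
\text{odd viscosity:}\qquad&\cD_j(u,\mb)=(\partial_j\curl u,\,0),\\
\text{uniform field:}\qquad&\cD_j(u,\mb)=(\partial_j\mb,\,\partial_ju).
\end{align*}
The second is of first order. It arises when the total magnetic field is $\mb+\dot w(t)$, with the uniform part imposed from outside.

\begin{cor}\label{C:MHD}
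Assume (C.1), (F.1) and (G.1), and let $w$ be adapted, c\`adl\`ag and $\rho$-irregular. Theorem \ref{T:main} and Lemma \ref{L:reg} hold for the MHD equations in each of the following cases:
\begin{itemize}
\item[(a)] odd viscosity and $\rho>3/4$, which includes L\'evy processes with $\alpha>3/2$;
\item[(b)] a uniform field and $\rho>3/2$, which includes fractional Brownian motions with $\mathsf H<1/3$.
\end{itemize}
\end{cor}

\begin{proof}
(a) The first term of $b$ was treated in Corollary \ref{C:NS}. Each of the other terms contains exactly one velocity $u_i$. Integration in time replaces it by $\bar u_i=\int_s^tU_ru_i\,dr$. Since $4\rho>3$,
\begin{equation}\label{E:avg}
\|\bar u_i\|_{L^\infty}\le CK(t-s)^\gamma\int(1+|\xi|^2)^{-\rho}|\hat u_i(\xi)|\,d\xi\le CK(t-s)^\gamma|u_i|.
\end{equation}
The same bound holds for $\nabla\bar u_3$ in terms of $|\nabla u_3|$. Put the derivative on the third argument of $b_0$, and estimate the two magnetic factors in $L^2$. This gives \eqref{E:D}.

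(b) In the Els\"asser variables $z^\pm=u\pm\mb$, the operator $U_r$ translates $z^\pm$ by $\pm w(r^-)$, and
\[
2b(x_1,x_2,x_3)=b_0(z_1^-,z_2^+,z_3^+)+b_0(z_1^+,z_2^-,z_3^-).
\]
By translation invariance of $b_0$,
\[
2\int_s^tb_r(x_1,x_2,x_3)\,dr=\sum_\pm b_0(\bar z_1^{\,\mp},z_2^\pm,z_3^\pm),\qquad\bar z_1^{\,\mp}=\int_s^tz_1^\mp(\cdot\mp2w(r))\,dr.
\]
Since $2\rho>3$, we have
\[
\|\bar z_1^{\,\mp}\|_{L^\infty}\le C\|\Gamma_{s,t}\|_{L^2}\,|z_1^\mp|\le CK(t-s)^\gamma|x_1|,
\]
and \eqref{E:D} follows.
\end{proof}

\subsection{Boussinesq equations}

The unknown is the pair $(u,\vartheta)$ of velocity and temperature, in $\HH=L^2_\sigma\times L^2$. For $\nu,\nu_2>0$ let
\begin{gather*}
\cA(u,\vartheta)=\bigl(-\nu\Delta u-\Pi(\vartheta e_3),\,-\nu_2\Delta\vartheta-u\cdot e_3\bigr),\qquad\cD_j(u,\vartheta)=(\partial_j\curl u,\,0),\\
b(x_1,x_2,x_3)=b_0(u_1,u_2,u_3)+b_0(u_1,\vartheta_2,\vartheta_3).
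\end{gather*}

\begin{cor}
Assume (C.1), (F.1) and (G.1), and let $w$ be adapted, c\`adl\`ag and $\rho$-irregular with $\rho>3/4$. Then Theorem \ref{T:main} and Lemma \ref{L:reg} hold for the Boussinesq equations.
\end{cor}

\begin{proof}
Condition \eqref{E:D} follows from the proof of Corollary \ref{C:NS} for the first term of $b$, and from \eqref{E:avg} for the second.
\end{proof}

\subsection{Euler equations}

Consider \eqref{E:NSintro} with $\nu=0$ and $f=0$, for a fixed c\`adl\`ag path $w$. In the notation of the Navier--Stokes case, put
\[
Q_r(x,y)=\tfrac12\bigl(B_r(x,y)+B_r(y,x)\bigr).
\]
By Bernstein's inequality, $P_NQ_r$ extends to a bilinear map $\HH\times\HH\to\HH$ of norm at most $CN^{5/2}$. We call $u=U(w)v$ a \emph{weak solution} if $v:[0,T]\to\HH$ is bounded and measurable, and
\[
P_Nv(t)=P_Nu_0-\int_0^tP_NQ_r(v,v)\,dr\qquad\text{for all }t\in[0,T],\ N<\infty.
\]

\begin{theorem}\label{T:euler}
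Let $w$ be $\frac54$-irregular, for instance almost any path of a fractional Brownian motion with $\mathsf H<2/5$. Then for every $u_0\in L^2_\sigma$ there is exactly one weak solution $u$. It has the following properties.
\begin{itemize}
\item[(i)] $|u(t)|=|u_0|$ for all $t$, and the map $u_0\mapsto u(t)$ is Lipschitz on bounded sets of $L^2_\sigma$.
\item[(ii)] If $u_0\in H^k$ with $k\in\mathbb N$, then $u$ is bounded in $H^k$ on $[0,T]$.
\item[(iii)] Let $u^\nu$ solve \eqref{E:NSintro} with $f=0$ and initial value $u_0$. As $\nu\to0$, we have $u^\nu(t)\to u(t)$ in $L^2$ for every $t$, and $\nu\int_0^T|\nabla u^\nu|^2dt\to0$.
\end{itemize}
\end{theorem}

The proof is given in Appendix B.

\section{Appendix A: Proof of Lemma \ref{L:irr}}

Let $(\mathcal G_q)$ be the natural filtration of $w$ in case (a). In case (b) let it be the filtration of the Mandelbrot--Van Ness representation; then $w(r)$, given $\mathcal G_q$, is Gaussian with covariance $c(r-q)^{2\mathsf H}I$. In both cases, for $|\zeta|\ge1$,
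\[
\int_q^T\bigl|\E[e^{i\zeta\cdot w(r)}\,|\,\mathcal G_q]\bigr|\,dr\le C\tau,\qquad\tau:=|\zeta|^{-\alpha}.
\]
Let $t-s\ge\tau$. Divide $[s,t]$ by points $t_i$ into at most $2(t-s)/\tau$ intervals of length at most $\tau$. The martingale $\E[\Gamma_{s,t}(\zeta)|\mathcal G_{t_i}]$ differs from $\Gamma_{s,t_i}(\zeta)$ by at most $C\tau$. Its initial value and its increments are therefore bounded by $C\tau$. The Azuma--Hoeffding inequality gives
\[
\PP\bigl(|\Gamma_{s,t}(\zeta)|>\lambda\sqrt{\tau(t-s)}\bigr)\le Ce^{-c\lambda^2}.
\]
This bound is trivial when $t-s<\tau$.

Take $\lambda=n$ and a $2^{-n\alpha}$-net in the set of $(s,t,\zeta)$ with $s\le t$ and $2^n\le|\zeta|\le2^{n+1}$. The net can be chosen with at most $C2^{Cn}$ points. By the Borel--Cantelli lemma, a.s.\ for all large $n$,
\[
|\Gamma_{s,t}(\zeta)|\le n2^{-n\alpha/2}(t-s)^{1/2}\quad\text{on the net}.
\]
The function $\Gamma$ is Lipschitz in $(s,t,\zeta)$, with constant $C(1+\sup|w|)$. So the bound extends, with a random constant, to all points with $t-s\ge2^{-n\alpha}$. For the remaining points it follows from $|\Gamma_{s,t}|\le t-s$.

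Hence, for $\rho<\rho'<\alpha/2$, there is an a.s.\ finite $K$ with $|\Gamma_{s,t}(\zeta)|\le K(t-s)^{1/2}(1+|\zeta|)^{-\rho'}$. Interpolating with $|\Gamma_{s,t}|\le t-s$ gives \eqref{E:irr} with $\gamma=1-\rho/(2\rho')>\frac12$. \qed

\section{Appendix B: Proof of Theorem \ref{T:euler}}

Steps 3 and 4 follow the Young integration scheme of \cite{ChG}. Step 2 shows that every weak solution belongs to the class in which that scheme works. Here $\langle x\rangle$ is the $\gamma$-H\"older seminorm of an $\HH$-valued function. Constants may depend on $K$, $\gamma$, $T$ and a bound for the $L^2$ norms of the solutions considered.

\medskip\noindent\textbf{Step 1. Bilinear estimates.} We claim that for $1\le N\le L$
\begin{align}
\Bigl|\int_s^tP_NQ_r(x,y)\,dr\Bigr|&\le C(t-s)^\gamma|x|\,|y|,\label{E:Q1}\\
\Bigl|\int_s^tP_NQ_r((1-P_L)x,y)\,dr\Bigr|&\le C(N/L)^{5/4}(t-s)^\gamma|x|\,|y|.\label{E:Q2}
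\end{align}
Indeed,
\[
\Pi(x\cdot\nabla y+y\cdot\nabla x)=\Pi(\curl x\times y+\curl y\times x).
\]
On helical components the symbol of the right-hand side is bounded by $|a_1-a_2|\le D$. Thus \eqref{E:Q1} follows from \eqref{E:irr} and Lemma \ref{L:mult}.

For \eqref{E:Q2} we may assume $L\ge4N$. Then the output frequency satisfies $|\xi_3|\le N$, while $|\xi_1|\ge3L/4$. So $\xi_3$ is the shortest of the three, and Lemma \ref{L:phase} gives $|\Phi|\ge|\xi_3|L/6$. In divergence form the symbol is bounded by $|\xi_3|$. We conclude by \eqref{E:CS}, since
\[
\int_{|\xi_3|\le N}|\xi_3|^2(|\xi_3|L)^{-5/2}\,d\xi_3=C(N/L)^{5/2}.
\]

Next let $Z_r$ be a bounded family of bilinear maps with $\|\int_s^tZ_r\,dr\|\le K'(t-s)^\gamma$. Approximate $\gamma$-H\"older functions $x,y$ by their values at the left ends of dyadic subintervals, and sum the differences of consecutive levels. Since $2\gamma>1$, we obtain Young's estimate
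\begin{equation}\label{E:young}
\Bigl|\int_s^t\bigl[Z_r(x(r),y(r))-Z_r(x(s),y(s))\bigr]dr\Bigr|\le CK'(t-s)^{2\gamma}\bigl(\langle x\rangle\sup|y|+\langle y\rangle\sup|x|\bigr).
\end{equation}
Suppose that $\sup|x|,\sup|y|\le C$ and $\langle x\rangle,\langle y\rangle\le Ca$ with $a\ge1$. Applying \eqref{E:young} on $\lceil a^{1/\gamma}\rceil$ equal pieces of $[s,t]$ gives
\begin{equation}\label{E:young2}
\Bigl|\int_s^tZ_r(x(r),y(r))\,dr\Bigr|\le CK'a^\theta(t-s)^\gamma,\qquad\theta=\frac{1-\gamma}\gamma<1.
\end{equation}

\medskip\noindent\textbf{Step 2. Regularity in time.} Let $v$ be a weak solution, and put $a_L=1+\langle P_Lv\rangle$. The function $P_Lv$ is bounded and has Lipschitz constant at most $CL^{5/2}$. Hence
\begin{equation}\label{E:p0}
a_L\le CL^{p_0},\qquad p_0=\tfrac52\gamma,\qquad\theta p_0=\tfrac52(1-\gamma)<\tfrac54.
\end{equation}
By symmetry of $Q_r$,
\[
Q_r(P_{2L}v,P_{2L}v)-Q_r(P_Lv,P_Lv)=Q_r((P_{2L}-P_L)v,(P_{2L}+P_L)v).
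\]
Summing this over dyadic scales and using \eqref{E:Q2} and \eqref{E:young2}, we get for $L\ge N$
\begin{equation}\label{E:tail}
\Bigl|\int_s^tP_N\bigl[Q_r(v,v)-Q_r(P_Lv,P_Lv)\bigr]dr\Bigr|\le C(t-s)^\gamma\sum_{j\ge0}\Bigl(\frac N{2^jL}\Bigr)^{5/4}a_{2^{j+1}L}^\theta.
\end{equation}
Take $L=N$, and estimate the term $Q_r(P_Nv,P_Nv)$ by \eqref{E:Q1} and \eqref{E:young2}. The equation then gives
\[
a_N\le C\sum_{j\ge0}2^{-5j/4}a_{2^{j+1}N}^\theta.
\]
Put $A_p=\sup_{N\ge1}N^{-p}a_N$. Since $\theta p_0<\frac54$, there is $C_1\ge1$ with $A_{\theta p}\le C_1A_p^\theta$ for all $p\in[0,p_0]$. By iteration,
\[
a_N\le C_1^{1/(1-\theta)}\bigl(A_{p_0}N^{p_0}\bigr)^{\theta^j}\qquad\text{for every }j.
\]
Letting $j\to\infty$ and then $N\to\infty$, we obtain $\langle v\rangle\le C$.

\medskip\noindent\textbf{Step 3. Uniqueness and conservation of energy.} Let $v_1,v_2$ be weak solutions and $d=v_1-v_2$. Then
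\[
P_N(d(t)-d(s))=-\int_s^tP_NQ_r(d,v_1+v_2)\,dr.
\]
On an interval $I=[s,s+\ell]$ with $\ell\le1$, \eqref{E:Q1} and \eqref{E:young} give
\[
\langle d\rangle_I\le C\bigl(|d(s)|+\ell^\gamma\langle d\rangle_I\bigr).
\]
Choosing $\ell$ small and iterating, we get
\begin{equation}\label{E:lip}
\sup|d|+\langle d\rangle\le C|d(0)|.
\end{equation}

By \eqref{E:Q1}, the limit $X_{s,t}(x)=\lim_N\int_s^tP_NQ_r(x,x)\,dr$ exists in $\HH$ and is continuous in $x$. It is orthogonal to $x$ for $x\in\VV$, hence for all $x\in\HH$. By \eqref{E:young},
\[
v(t)-v(s)=-X_{s,t}(v(s))+O((t-s)^{2\gamma}).
\]
Therefore $|v(t)|^2-|v(s)|^2=O((t-s)^{2\gamma})$, and $|v|$ is constant. Together with \eqref{E:lip}, this proves uniqueness and (i).

\medskip\noindent\textbf{Step 4. Regularity in space.} By the Leibniz rule, \eqref{E:Q1} also holds with $H^k$ norms. Suppose that $v\in C^\gamma([0,T];H^k)$ and $u_0\in H^{k+1}$. The proof of \eqref{E:lip}, carried out in $H^k$ for the pair $T_hv,v$, gives
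\[
\|T_hv-v\|_{C^\gamma([0,T];H^k)}\le C_v|h|\,\|u_0\|_{H^{k+1}}.
\]
Hence $v\in C^\gamma([0,T];H^{k+1})$. Induction, starting from Step 2, proves (ii).

\medskip\noindent\textbf{Step 5. Existence and the inviscid limit.} For $\nu\in(0,1]$ let $u^\nu=U(w)v^\nu$ be the solution from Corollary \ref{C:NS}. It satisfies
\begin{equation}\label{E:ee}
|v^\nu(t)|^2+2\nu\int_0^t|\nabla v^\nu|^2dr=|u_0|^2.
\end{equation}
The functions $P_Lv^\nu$ have Lipschitz constants at most $CL^{5/2}$. So \eqref{E:p0} and \eqref{E:tail} hold uniformly in $\nu$. Moreover, every sequence $\nu\to0$ has a subsequence along which $v^\nu(t)\rightharpoonup v(t)$ for all $t$. The limit $v$ also satisfies \eqref{E:p0} and \eqref{E:tail}. For fixed $N$, the right-hand side of \eqref{E:tail} is $O(L^{\theta p_0-5/4})$, which tends to zero as $L\to\infty$.

Fix $L$ and $\varphi\in P_N\HH$. For each $r$, the fields $P_LU_rv^\nu(r)$ are bounded in $L^2\cap L^\infty$ and converge pointwise, while $\nabla U_r\varphi$ vanishes at infinity. Therefore
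\[
\bigl(Q_r(P_Lv^\nu,P_Lv^\nu),\varphi\bigr)\to\bigl(Q_r(P_Lv,P_Lv),\varphi\bigr),
\]
boundedly in $r$. Letting first $\nu\to0$ and then $L\to\infty$, we see that $v$ is a weak solution.

By uniqueness, the whole family converges weakly. Since $|v(t)|=|u_0|$, identity \eqref{E:ee} shows that the convergence is strong and that the dissipation tends to zero. This proves (iii). \qed

\end{document}
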